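\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\EMD}{\mathrm{EMD}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfW}{\mathsf{W}}
\newcommand{\tO}{\tilde O}
\newcommand{\val}{\operatorname{val}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Wasserstein Distances via Closest Pair:\\ A Tight Reduction and Arbitrary Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Beretta, Cohen-Addad, Jayaram and Waingarten showed that an $n^{2-\phi}$-time algorithm for $(1+\eps)$-approximate Closest Pair (CP) yields an $n^{2-\Omega(\phi)}$-time estimate of the Earth Mover's Distance (EMD) in $\ell_p$, $p\in[1,2]$. We find the best exponent for computing the matching by such a reduction, and we remove the restriction to EMD. Suppose that $c$-approximate CP takes time $n^{2-\phi}$ in some metric space. We prove two results:
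\begin{itemize}
\item A $c(1+\eps)$-approximate EMD matching can be found in time $\tO(n^{2-\phi/2})$. No reduction that uses CP as a black box has a better exponent, already for $c=1$.
\item For every $q\in[1,\infty]$, a $c(1+\eps)$-approximate Wasserstein-$q$ matching can be found in time $\tO(n^{2-\Omega(\phi)})$. In high-dimensional $\ell_p$ this gives a $(1+\eps)$-approximation in time $n^{2-\tilde\Omega(\eps^{1/3})}$. For $q>1$ the previous bound was $n^{2-\Omega(\eps)}$.
\end{itemize}
The second result follows from a statement with no geometry in it. \emph{Exact} minimum-cost perfect matching takes truly subquadratic time whenever a negative reduced cost can be detected in truly subquadratic time.
\end{abstract}

\section{Introduction}

This paper concerns optimal transport between two $n$-point sets $X,Y$ in a metric space. For $q\in[1,\infty)$, their Wasserstein-$q$ distance is
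\[
\sfW_q(X,Y)=\min_{M\text{ perfect matching}}\Big(\sum_{(u,v)\in M}\sfd(u,v)^q\Big)^{1/q},
\]
and $\sfW_\infty$ minimizes the longest matched distance. The case $q=1$ is the Earth Mover's Distance ($\EMD$). All of these are min-cost flow problems on a graph with $n^2$ edges, so a subquadratic algorithm must leave most of the graph unread.

\paragraph{The Spanner Approach.} One option is to replace the graph by a sparse one with nearly the same distances. In high-dimensional $\ell_p$, $p\in[1,2]$, Andoni and Zhang \cite{AZ23} obtained a $(1+\eps)$-approximation of $\EMD$ in time $n^{2-\Omega(\eps^2)}$ in this way. Directed spanners with $n^{2-\Omega(\eps)}$ edges followed \cite{JPSWZ26}. They apply to $\sfW_q$, and their size is nearly optimal. In a general metric, $c$-approximate batch nearest neighbor search gives spanners that approximate $\sfW_q$ within $O(ck^{2-1/q})$, at an overhead of about $n^{1/k}$ \cite{APSZ26}.

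\paragraph{The Closest Pair Approach.} Beretta, Cohen-Addad, Jayaram and Waingarten \cite{BCJW25} avoided spanners. They turned an $n^{2-\phi}$-time algorithm for $(1+\eps)$-approximate closest pair (CP) into an $n^{2-\Omega(\phi)}$-time $(1+O(\eps))$-approximation of $\EMD$ in $\ell_p$. With the polynomial method \cite{ACW16}, the running time becomes $n^{2-\tilde\Omega(\eps^{1/3})}$. Their reduction loses an unspecified constant in the exponent and returns a value rather than a matching. It also depends on tree embeddings and the triangle inequality, which do not handle the cost $\sfd^q$. This raises two questions.

\begin{quote}\centering\it
How much of the speed of closest pair can a reduction keep? For which costs does a reduction exist?
\end{quote}

For black-box reductions that output an $\EMD$ matching, exactly half of the saving in the exponent can be kept.

\begin{theorem}[Main Theorem, informal version of Theorems \ref{thm:emd} and \ref{thm:lower}]\label{thm:one}
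In any metric space and for any $c\ge1$, if $c$-approximate CP takes time $n^{2-\phi}$, then a $c(1+\eps)$-approximate $\EMD$ matching can be found in time $\tO(n^{2-\phi/2})$. Every black-box reduction needs time $\Omega(n^{2-\phi/2})$ to find one, already for $c=1$ and $\eps=1/10$.
\end{theorem}

A reduction exists for every monotone function of the distance, and even for costs that do not come from a metric.

\begin{theorem}[Arbitrary costs, informal version of Theorem \ref{thm:general}]\label{thm:two}
Let $w$ be an $n\times n$ matrix of polynomially bounded nonnegative integers. Suppose that, given $s$ rows, $s$ columns and numbers $a_u,a_v$, one can find an entry with $w_{uv}<a_u-a_v$, if there is one, in time $s^{2-\phi}$. Then an exact minimum-cost perfect matching can be found in time $n^{2-\Omega(\phi)}$.
\end{theorem}

For example, take costs in $\{0,1\}$. Maximum bipartite matching is then truly subquadratic in any graph where testing two vertex sets for an edge is truly subquadratic. The formal theorem also accepts approximate oracles, which gives the following.

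\begin{corollary}\label{cor:wq}
In any metric space, if $c$-approximate CP takes time $n^{2-\phi}$, then for every $q\in[1,\infty]$ a $c(1+\eps)$-approximate $\sfW_q$ matching can be found in time $\tO(n^{2-\phi/1600})$. In particular, in $(\mathbb R^d,\ell_p)$ with $p\in[1,2]$, a $(1+\eps)$-approximate $\sfW_q$ matching can be found in time $\poly(d)\cdot\tO(n^{2-\tilde\Omega(\eps^{1/3})})$.
\end{corollary}

Thus every Wasserstein distance can be approximated faster than the spanner approach allows. Three limits should be noted. We do not speed up CP itself, so for $q=1$ the saving remains of order $\eps^{1/3}$. The constant $1/1600$ is not optimized, and we do not know whether $1/2$ is attainable for arbitrary costs. Finally, our lower bound concerns finding a matching, not estimating its cost.

\subsection{High-Level Overview and Conceptual Contribution}

Both algorithms keep an explicit set $H$ of dual constraints and minimize a regularized dual objective over $H$ by min-cost flow. CP is used only to enlarge $H$. The main ideas are these.

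\begin{enumerate}
\item \textbf{Weights on a tree, not on pairs.} The algorithm of \cite{BCJW25} samples from implicit multiplicative weights on all $n^2$ pairs. We put explicit weights on the $\tO(n)$ edges of a tree. Only $\tO(n)$ pairs ever have to be found, each by one CP call on $\sqrt n$ points.
\item \textbf{A regularizer that adapts to the slacks.} For arbitrary costs there is no tree. We use a fixed convex function that restrains each vertex at the scale where it starts to have many nearly tight constraints.
\item \textbf{Rigid classes.} Most vertices then move together in large classes. The order of the slacks between two classes barely changes, so it can be preprocessed by CP.
\item \textbf{Few vertices move.} In a $\delta$ fraction of the run, only about $\delta^2n$ vertices leave their classes. We can afford to read their rows in full.
\end{enumerate}

\section{Technical Overview}

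\paragraph{EMD.} We minimize a weighted sum of squares of the potential differences along the edges of a tree, minus a multiple of the dual objective. We then greedily pack violated pairs into the tree, using the weights as capacities. Adding these pairs to $H$ forces the minimizer to move, which raises the minimum in proportion to the size of the packing. The minimum is bounded, so the packings are small in total. We can therefore increase the weight of every saturated edge by a fixed factor without increasing the total weight by much. It follows that each edge is saturated rarely, and so each pair is violated rarely. The average of the iterates is almost feasible.

\paragraph{Arbitrary costs.} Almost feasible is not enough for an exact matching, so here we stay feasible and follow a path. The regularizer has range $\tO(n)$. As in an interior point method, $\tO(R)$ steps of squared length $\beta=n/R^2$ reach the optimum. In one step, only $f=\tO(\beta)$ vertices can break away from their classes. Between two classes it thus suffices to enforce the nearly tight constraints together with $O(f^2)$ others, chosen to survive any $f$ defections. With $b$ nearly tight pairs per vertex and classes of size $k$, the set $H$ has about $nb+(nf/k)^2$ pairs. This is polynomially below $n^2/R$ when $f\sqrt R\ll k\le b\ll fR$.

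\section{Related Work}

\paragraph{Other reductions to proximity search.} Exact geometric matching reduces to about $n^{3/2}$ operations of a dynamic weighted nearest neighbor structure \cite{SA12}. This is subquadratic only when an operation takes less than $\sqrt n$ time. Large constant approximations of $\EMD$ reduce to dynamic approximate nearest neighbor search \cite{AS14}. Bipartite matching needs only $\tO(n)$ edge-detection queries \cite{BBEMN22}, and min-cost flow can be streamed in subquadratic space \cite{BSW26}. Neither result gives subquadratic time in our setting.

\paragraph{Ideas taken from earlier work.} From \cite{BCJW25} we take three ideas: allowing an error proportional to the tree distance, lowering the costs on a random set of pairs, and a union bound over the histories of the algorithm. Boosting a crude approximation for transshipment is due to Sherman \cite{She17}. Constraint generation with reweighting goes back to Clarkson \cite{Cla95}. Finding many witnesses by calling a detection algorithm on blocks is from \cite{VW18}. Exploiting the slow movement of a central path, together with expanders, is familiar from \cite{BLN20}.

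\section{Preliminaries}

\paragraph{Notation.} We write $u$ for a point of $X$, $v$ for a point of $Y$, and $x$ for either. The $2n$ points are distinct, their distances lie in $[1,\Phi]$, and a distance can be evaluated in $\tO(1)$ time. The notation $\tO$ hides factors polynomial in $\log n$, $\log\Phi$ and $1/\eps$. We may assume $c\le\Phi$ and $\eps\ge1/n$. For potentials $\pi$, let $\val(\pi)=\sum_u\pi_u-\sum_v\pi_v$. All algorithms succeed with high probability.

\paragraph{Approximate Closest Pair.} A $c$-approximate CP algorithm takes two sets of at most $s$ points and returns a pair, one point from each, within a factor $c$ of the closest. We assume that it runs in time $\tO(s^{2-\phi})$, where $\phi\in(0,1]$. Repetition makes its failure probability negligible. We use it through the following task.

\begin{definition}[Pricing]
Let $w^-\le w^+$ be matrices indexed by $X\times Y$. A \emph{pricing call of size $s$} takes $X'\subseteq X$ and $Y'\subseteq Y$ of size at most $s$, and a number $a_x$ for each of their points. It either returns a pair of $X'\times Y'$ with $w^-_{uv}<a_u-a_v$, or correctly asserts that $w^+_{uv}\ge a_u-a_v$ throughout $X'\times Y'$.
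\end{definition}

\begin{lemma}\label{lem:pricing}
Let $g$ be nondecreasing, $w^-=g(\sfd)$ and $w^+=g(c(1+\eps)\sfd)$. A pricing call of size $s$ takes time $\tO(s^{2-\phi})$.
\end{lemma}
\begin{proof}
For each power $r$ of $1+\eps$ in $[1,(1+\eps)\Phi]$, consider the pairs with $a_u>a_v+g(cr)$. Sort the numbers $a_u$ and $a_v+g(cr)$ together and halve the list recursively. This splits these pairs into $O(\log s)$ levels of rectangles, and the sides on each level have total length at most $2s$. Run CP on each rectangle. A returned pair at distance at most $cr$ has $w^-_{uv}\le g(cr)<a_u-a_v$, and we output it. If some pair has $w^+_{uv}<a_u-a_v$, then it lies in a rectangle for the least $r\ge\sfd(u,v)$, and CP succeeds on that rectangle.
\end{proof}

\begin{fact}[\cite{CKL22,BNW22}]\label{fact:flow}
Consider minimizing a sum of convex piecewise linear functions of differences $\pi_x-\pi_{x'}$, subject to constraints $\pi_x-\pi_{x'}\le r$. If there are $m$ pieces and constraints, with integer data bounded by $U$, then an integral minimizer can be found in time $m^{1+o(1)}\polylog U$.
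\end{fact}

Indeed, this problem is the dual of min-cost flow, and optimal potentials are distances in the optimal residual graph. Terms in a single variable are differences with a root fixed at $0$.

\section{Computing EMD via Reweighted Tree Potentials}

We start from a tree embedding, constructed in Appendix \ref{app}.

\begin{lemma}\label{lem:tree}
In time $\tO(n^{2-\phi/2})$ one can sample a rooted tree $T$ whose leaves are $X\cup Y$, all at depth $h=\tO(1)$, and whose edge lengths $\ell_e$ depend only on depth. It satisfies $\sfd_T\ge\sfd$ and $\mathbf E[\sfd_T(u,v)]\le O(c\log^2n)\,\sfd(u,v)$.
\end{lemma}

Fix an optimal matching $M^*$. With probability $0.9$ we have $\sfd_T(M^*)\le O(c\log^2n)\cdot\EMD$, and we assume this. Let $m=\tO(n)$ be the number of tree edges. Potentials now live on all nodes of $T$, with the root at $0$. For an edge $e$, let $z_e(\pi)=(\pi_{\rm child}-\pi_{\rm parent})/\ell_e$. For $H\subseteq X\times Y$, put
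\[
P_H=\{\pi:\ |z_e(\pi)|\le1\text{ for all }e,\quad \pi_u-\pi_v\le\sfd(u,v)\text{ for all }(u,v)\in H\},\qquad \opt(H)=\max_{P_H}\val.
\]
By duality, $\opt(H)$ is the least cost of sending one unit out of each $u$ and into each $v$, using $T$ and the arcs $H$. An optimal integral flow can be split into paths in near-linear time \cite{ST83}. By the triangle inequality, their endpoints form a matching of cost at most $\opt(H)$. Let $\tau=\opt(\emptyset)\le\sfd_T(M^*)$ and $\eta=\eps/\log^2n$.

\begin{lemma}[Packing]\label{lem:pack}
Given $\pi$ and weights $\omega_e>0$, one can find in time $\tO(n^{2-\phi/2})$ at most $m$ pairs $p$ and amounts $f_p>0$ as follows. Let $L_e=\ell_e\sum f_p$, summed over the chosen pairs whose tree path contains $e$. Call $e$ \emph{saturated} if $L_e=\omega_e$. Then $L_e\le\omega_e$ for all $e$, and:
\begin{enumerate}[(a)]
\item every chosen pair has $\pi_u-\pi_v>\sfd(u,v)+\eta\,\sfd_T(u,v)$;
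\item every pair with $\pi_u-\pi_v>c(1+\eps)\sfd(u,v)+\eta\,\sfd_T(u,v)$ has a saturated edge on its path.
\end{enumerate}
\end{lemma}
\begin{proof}
Process the internal nodes one at a time. At a node, let $D$ be twice its distance to the leaves below it. Call such a leaf active if its path to the node has no saturated edge. Split the leaves from $X$, and those from $Y$, into groups of at most $\sqrt n$. For each pair of groups, apply Lemma \ref{lem:pricing} to their active leaves, with $g(r)=r$, $a_u=\pi_u-\eta D$ and $a_v=\pi_v$. If a pair $p$ is returned, raise $f_p$ until an edge on its path is saturated, and repeat the call.

Property (a) holds because $\sfd_T(u,v)\le D$. A pair violating (b) would be active at the last call for its groups at its least common ancestor. There $D=\sfd_T(u,v)$, so that call would have returned a pair. Each successful call saturates a new edge, so there are at most $m$ of them. There are $O(n)$ pairs of groups at each depth. In total we make $\tO(n)$ calls, each costing $\tO(n^{1-\phi/2})$.
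\end{proof}

\paragraph{Algorithm.} Start with $H=\emptyset$ and all $\omega_e=1$. Repeat $I=\Theta(h\eta^{-4}\log m)$ times:
\begin{enumerate}
\item Find $\pi\in P_H$ that minimizes, up to an additive $m/I$,
\[
F(\pi)=\sum_e\omega_ez_e(\pi)^2+\frac{m}{\eta\tau}\big(\tau-\val(\pi)\big).
\]
\item Apply Lemma \ref{lem:pack} and add the chosen pairs to $H$.
\item Multiply $\omega_e$ by $1+\eta^3$ for every saturated $e$.
\end{enumerate}

\begin{lemma}\label{lem:weights}
Throughout the algorithm, $\sum_e\omega_e=O(m)$.
\end{lemma}
\begin{proof}
Let $F_i$, $H_i$ and $\pi^i$ be the function, the set and the point in step 1 of round $i$. After the last round, take $\pi^{I+1}$ to be an exact minimizer. Let $\Lambda_i=\sum_eL_e=\sum_pf_p\sfd_T(p)$ in round $i$, and let $\Delta_e=z_e(\pi^{i+1})-z_e(\pi^i)$.

The point $\pi^{i+1}$ satisfies the new constraints. By (a), $\sum\ell_e|\Delta_e|\ge\eta\,\sfd_T(p)$ along the path of each chosen pair $p$. Hence $\sum_eL_e|\Delta_e|\ge\eta\Lambda_i$, and Cauchy--Schwarz gives $\sum_e\omega_e\Delta_e^2\ge\eta^2\Lambda_i$.

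The midpoint of $\pi^i$ and $\pi^{i+1}$ lies in $P_{H_i}$, so its $F_i$-value is at least $F_i(\pi^i)-m/I$. Since $F_i$ is quadratic,
\[
F_{i+1}(\pi^{i+1})\ge F_i(\pi^{i+1})\ge F_i(\pi^i)-2m/I+\eta^2\Lambda_i/2.
\]
The point $0$ is always feasible, so $0\le F_i(\pi^i)\le m/\eta+m/I$. Summing over rounds gives $\sum_i\Lambda_i=O(m/\eta^3)$. Round $i$ adds at most $\eta^3\Lambda_i$ to the total weight.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{theorem}[Main Theorem, formal]\label{thm:emd}
If $c$-approximate CP takes time $\tO(s^{2-\phi})$ on $s$ points, then a perfect matching of cost at most $c(1+\eps)\EMD(X,Y)$ can be found in time $\tO(n^{2-\phi/2})$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:weights}, each edge is saturated in $O(\eta^{-3}\log m)$ rounds. A path has at most $2h$ edges, so each pair satisfies the inequality in (b) in at most $\eta I$ rounds. In those rounds we still have $\pi_u-\pi_v\le\sfd_T(u,v)$. The average $\bar\pi$ of the iterates therefore satisfies
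\[
\bar\pi_u-\bar\pi_v\le c(1+\eps)\sfd(u,v)+2\eta\,\sfd_T(u,v)\qquad\text{for all }u,v.
\]
Now compare $\pi^i$ with a maximizer of $\val$ on $P_{H_i}$. Lemma \ref{lem:weights} gives $\val(\pi^i)\ge\opt(H_i)-O(\eta\tau)\ge\opt(H)-O(\eta\tau)$, where $H$ is the final set. Summing the displayed inequality over $M^*$ gives
\[
\opt(H)\le c(1+\eps)\EMD+O(\eta)\,\sfd_T(M^*)\le c(1+O(\eps))\EMD.
\]
We output the corresponding matching and rescale $\eps$. Taking the best of $O(\log n)$ runs boosts the success probability.

For step 1, replace each square by its interpolation with $\tO(1)$ pieces, round the data to $\tO(1)$ bits, and use Fact \ref{fact:flow}. Since $|H|\le mI$, this takes time $\tO(n^{1+o(1)})$. Step 2 dominates.
\end{proof}

\section{A Lower Bound for Black-Box Reductions}

A \emph{black-box reduction} sees the metric only through CP queries on two disjoint subsets of $X\cup Y$. A query on $s$ points costs $s^{2-\phi}$ and returns an exact closest pair with its distance. Distance queries are the case $s=2$. The algorithm of Theorem \ref{thm:emd} is of this kind.

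\begin{theorem}\label{thm:lower}
A black-box reduction that finds a $1.1$-approximate $\EMD$ matching with probability $2/3$ has expected cost $\Omega(n^{2-\phi/2})$ on some metric.
\end{theorem}
\begin{proof}
Choose a uniformly random function $f:X\to Y$. The \emph{planted} pairs $(u,f(u))$ have distance $1$, and all other distances are $2$. With high probability, $\EMD=2n-|f(X)|\le1.37n$. A $1.1$-approximate matching then contains at least $0.49n$ planted pairs.

The oracle probes the pairs of $X\times Y$ in a query in a fixed order, and stops at the first planted pair. If there is none, it returns a fixed pair of the query. We show the reduction all the probes. Call $u$ \emph{resolved} once $f(u)$ has been found or $n/2$ pairs at $u$ have been probed. In the latter case we reveal $f(u)$.

Let $\Pi$ count the first probes of pairs at unresolved points, and let $N$ count those among them that hit a planted pair. Each such probe hits with conditional probability in $[1/n,2/n]$, so $\mathbf E\Pi\le n\,\mathbf EN$. The number of resolved points is at most $N+2\Pi/n$, which has expectation at most $3\,\mathbf EN$. An unresolved $u$ is matched to $f(u)$ with probability at most $2/n$. Thus the output has at most $3\,\mathbf EN+2$ planted pairs in expectation, and so $\mathbf EN=\Omega(n)$.

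A query on $s$ points contributes at most $\min(1,2s^2/n)\le2s^{2-\phi}/n^{1-\phi/2}$ hits in expectation. The bound follows.
\end{proof}

\section{Arbitrary Costs via Path Following}

\begin{theorem}[Arbitrary costs, formal]\label{thm:general}
Let $w^-\le w^+$ have entries in $\{0,\dots,W\}$, where $1\le W\le\poly(n)$. Suppose that an entry can be computed in time $\tO(1)$ and that a pricing call of size $s$ takes time $\tO(s^{2-\phi})$. Then in time $\tO(n^{2-\phi/1600})$ one can find a perfect matching $M$ with $w^-(M)\le\min_{M'}w^+(M')$.
\end{theorem}

In this section and the next, $\tO$ hides only powers of $\log n$, apart from the cost of entries and pricing calls. We take $n$ large and set
\[
\rho=n^{1/200},\qquad R=\rho^9,\qquad \beta=n/R^2,\qquad b=n/\rho^{12},\qquad k=n/\rho^{13},\qquad \delta=\rho^{-\phi/8}.
\]
Let $Q$ contain each pair independently with probability $\rho^{-1/4}$. Put $w=w^-$ on $Q$ and $w=w^+$ elsewhere. It suffices to find a minimum-cost perfect matching for $w$. We call its cost $\mathrm{OPT}$.

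\subsection{The Regularizer}

The \emph{slack} of $e=(u,v)$ is $s_e(\pi)=w_{uv}-\pi_u+\pi_v$. Let $S$ contain each pair independently with probability $p=R^7/b$. Put $U=3nW$ and $\zeta=1/(4n)$. For a set $H$ of pairs, we now define
\[
P_H=\{\pi\in[-U,U]^{X\cup Y}:\ s_e(\pi)\ge0\text{ on }H,\quad s_e(\pi)\ge\zeta\text{ on }S\},\qquad P=P_{X\times Y}.
\]
Iterates lie on a sufficiently fine grid of mesh $1/\poly(n)$ that contains $\zeta$. Rounding all coordinates down to the grid preserves membership in $P$.

The \emph{scales} are $\theta_j=(1+1/\ln n)^j\,\zeta/(3\ln n)$, for $j=0,1,\dots$ up to the first scale above $3U$. Define
\[
N_{x,j}(\pi)=\sum_{e\ni x}\exp\big(-s_e(\pi)/\theta_j\big),\qquad \Psi(\pi)=\sum_{x,j}\ln\big(1+N_{x,j}(\pi)/b\big).
\]
Let $\hat N_{x,j}$ be $1/p$ times the same sum restricted to $S$, and define $\hat\Psi$ from $\hat N$ in the same way. Each term of $\Psi$ and $\hat\Psi$ is convex. On every $P_H$ we have $0\le\hat\Psi\le\nu$ for some $\nu=\tO(n)$. We measure movement by
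\[
J(\pi,\pi')=\Psi(\pi)+\Psi(\pi')-2\Psi\big(\tfrac{\pi+\pi'}2\big),
\]
and we define $\hat J$ likewise from $\hat\Psi$.

\begin{lemma}\label{lem:sample}
With high probability, the following holds for all $\pi,\pi'\in P$. We have $|J(\pi,\pi')-\hat J(\pi,\pi')|\le\beta$, and only $O(\beta)$ vertices have $N_{x,0}(\pi)\ge b$.
\end{lemma}
\begin{proof}
Fix a point of the box with nonnegative slacks, a scale and a side. Let $\eta=R^{-2.2}$. By Bernstein's inequality, $|\hat N_{x,j}-N_{x,j}|>\eta(b+N_{x,j})$ has probability at most $2\exp(-\eta^2pb/3)$, independently over the vertices $x$ of that side. Since $\eta^3pb=R^{0.4}$, more than $\eta n$ vertices fail with probability $\exp(-\Omega(nR^{0.4}))$.

Take a union bound over a net of $\exp(\tO(n))$ points. At every point of $P$, the terms of $\Psi$ and $\hat\Psi$ then differ by $\tO(\eta n)=o(\beta)$ in total absolute value. This gives the first claim. The second follows because $s_e\ge\zeta$ on $S$ forces $\hat N_{x,0}\le1$.
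\end{proof}

Let $A_{x,j}(\pi)$ be the vector with coordinates $b^{-1/2}\exp(-s_e(\pi)/2\theta_j)$, for $e\ni x$. Its squared Euclidean norm is $N_{x,j}(\pi)/b$.

\begin{lemma}\label{lem:move}
Let $A=A_{x,j}(\pi)$ and $A'=A_{x,j}(\pi')$. If $\|A\|=O(1)$, then the $(x,j)$ term of $J(\pi,\pi')$ is $\Omega(\min\{1,\|A-A'\|^2\})$.
\end{lemma}
\begin{proof}
Let $Z=(1+\|A\|^2)(1+\|A'\|^2)$. The term equals $\ln\big(Z/(1+\langle A,A'\rangle)^2\big)$, which is at least $1-(1+\langle A,A'\rangle)^2/Z$. By Cauchy--Schwarz this is at least $\|A-A'\|^2/Z$. Finally, $Z=O(1+\|A-A'\|^2)$.
\end{proof}

\subsection{The Algorithm}

The next proposition, proved in Section \ref{sec:ds}, supplies the constraints. We write $\pi_\lambda=\pi+\lambda(z-\pi)$.

\begin{proposition}\label{prop:ds}
There are a power of two $K=\polylog(n)$ and a data structure with the following guarantee. It receives $\tO(R)$ adaptively chosen grid points $\pi^0,\pi^1,\ldots\in P$ with $J(\pi^i,\pi^{i+1})\le3\beta$. For each $\pi=\pi^i$ it returns a set $H$ of $\tO(n^2/(\rho R))$ pairs that contains a perfect matching and satisfies:
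\begin{enumerate}[(a)]
\item Every pair outside $H$ has slack at least $\theta_0/2$ at $\pi$.
\item Let $z\in P_H$ be a grid point and $\lambda\in[1/\poly(n),1/K]$ a power of two. If $\pi_\lambda\in P$ and $J(\pi,\pi_\lambda)\le2\beta$, then $\pi_{2\lambda}\in P$.
\end{enumerate}
The total time is $\tO(\delta n^2)$.
\end{proposition}

Let $F_t(\pi)=\hat\Psi(\pi)+t\,(\max_P\val-\val(\pi))$. The algorithm uses only differences of $F_t$, so it need not know $\max_P\val$. Start with $\pi_u=-U$, $\pi_v=U$ and $t=1/(4nU)$, and repeat:
\begin{enumerate}
\item Obtain $H$ for the current $\pi$. Find a grid point $z\in P_H$ with $F_t(z)\le\min_{P_H}F_t+\beta$.
\item If $F_t(\pi)-F_t(z)>\beta$, take a \emph{step}. Start from a small enough power of two $\lambda=1/\poly(n)$. Double $\lambda$ until $\lambda=1/K$ or $\hat J(\pi,\pi_{2\lambda})>\beta$. Replace $\pi$ by $\pi_\lambda$, rounded down.
\item Otherwise, if $t<4(\nu+2\beta)$, multiply $t$ by $1+1/R$. If $t\ge4(\nu+2\beta)$, output a minimum-cost perfect matching of $H\cup S$ and stop.
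\end{enumerate}

\begin{lemma}\label{lem:iter}
The iterates satisfy the hypotheses of Proposition \ref{prop:ds}. In particular, there are $\tO(R)$ of them.
\end{lemma}
\begin{proof}
Consider a step. For the initial $\lambda$, we have $\pi_\lambda\in P$ by (a), and $\hat J(\pi,\pi_\lambda)\le\beta$. Whenever these two conditions hold, Lemma \ref{lem:sample} gives $J(\pi,\pi_\lambda)\le2\beta$, and then (b) gives $\pi_{2\lambda}\in P$. So both conditions survive each doubling. The new point lies in $P$, and the step has $J\le3\beta$ after rounding.

Each step lowers $F_t$ by $\Omega(\beta/K)$. If $\lambda=1/K$, this follows from convexity. Otherwise $\hat J(\pi,\pi_{2\lambda})>\beta$ and $F_t(\pi_{2\lambda})\le F_t(\pi)$, so $F_t(\pi_\lambda)<F_t(\pi)-\beta/2$.

It remains to bound the total decrease. Let $t_r=(1+1/R)^r/(4nU)$, $F_r=F_{t_r}$, $F_r^*=\min_PF_r$ and $\gamma_r=F^*_r-F^*_{r-1}\ge0$. The algorithm uses $O(R\log n)$ values of $r$, and $\sum_r\gamma_r\le\nu$. The starting point minimizes $\hat\Psi$, since it maximizes every slack. Hence $\gamma_0\le1$, and the decrease at $t_0$ is at most $1$.

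When we leave $t_r$ we have $F_r(\pi)\le F_r^*+2\beta$, because $P\subseteq P_H$. Also $F_{r+1}=F_r+(1+1/R)(F_r-F_{r-1})$ and $F_{r-1}(\pi)\ge F^*_{r-1}$. The decrease at $t_{r+1}$ is therefore at most
\[
F_{r+1}(\pi)-F^*_{r+1}\le6\beta+(1+1/R)\gamma_r-\gamma_{r+1}.
\]
These bounds sum to $O(\beta R\log n+\nu/R)=\tO(\beta R)$, so there are $\tO(R)$ steps.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general} and Corollary \ref{cor:wq}}

\begin{proof}[Proof of Theorem \ref{thm:general}]
At termination, $\min_{P_H}F_t\ge F_t(\pi)-2\beta\ge-2\beta$. Hence
\[
\max_{P_H}\val\le\max_P\val+(\nu+2\beta)/t\le\mathrm{OPT}+1/4.
\]
The matching problem on $H\cup S$ has an optimal dual with entries in $[-2nW,2nW]$, given by distances in the residual graph. Lowering it by $\zeta$ on $X$ gives a point of $P_H$ and loses $1/4$ in value. So the output costs at most $\mathrm{OPT}+1/2$. By integrality it is optimal.

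To find $z$, use the identity $\ln Z=\min_{\tau\ge0}(\tau-1+Z\exp(-\tau))$, valid for $Z\ge1$, on each term of $\hat\Psi$. Introduce a new potential $\pi_x-\theta_j\tau$ if $x\in X$, or $\pi_x+\theta_j\tau$ if $x\in Y$. Every summand is then a convex function of one difference of potentials. Interpolate $\exp(-r)$ on $r\ge0$ with $\tO(R^2)$ pieces, to relative error $R^{-3}$ plus additive error $1/\poly(n)$. This changes the objective by $o(\beta)$. Fact \ref{fact:flow} now applies, with size $\tO(|H|+pn^2R^2)=\tO(n^2/(\rho R))$. All iterations together take time $n^{2+o(1)}/\rho$, in addition to the $\tO(\delta n^2)$ of Proposition \ref{prop:ds}. Finally, $\delta=n^{-\phi/1600}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wq}]
Try all powers $B$ of $1+\eps$ in the relevant range and keep the best matching. For $q<\infty$, apply Lemma \ref{lem:pricing} and Theorem \ref{thm:general} with
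\[
g(r)=\min\big\{\lceil2n/\eps\rceil,\ \lfloor(n/\eps)(r/B)^q\rfloor\big\}.
\]
Take the least $B\ge c(1+\eps)\sfW_q$. Then the optimal matching has $w^+$-cost at most $n/\eps$, so the output has $\sum g(\sfd)\le n/\eps$. None of its terms is truncated, and thus $\sum(\sfd/B)^q\le1+\eps$. The approximation factor is $c(1+\eps)^3$, and we rescale $\eps$. For $q=\infty$, let $g(r)$ be $0$ for $r\le B$ and $1$ otherwise.

For $\ell_p$, embed into $\ell_1$ \cite{JS82}. There, $(1+\eps)$-approximate CP has $\phi=\Omega(\eps^{1/3}/\log(1/\eps))$ \cite{ACW16}.
\end{proof}

\section{Maintaining the Constraints via Pricing}\label{sec:ds}

We now prove Proposition \ref{prop:ds}. The iterations are divided into $\tO(1/\delta)$ \emph{epochs} of length $\lceil\delta R\rceil$. Everything is rebuilt in the first iteration of an epoch. Let $D=\delta^2n=(\delta R)^2\beta$. We use dynamic expander decomposition in the following form (see Appendix \ref{app}).

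\begin{lemma}[\cite{SW19,BBG22}]\label{lem:exp}
Consider $O(\log^2n)$ graphs on $X\cup Y$, with $m$ initial edges and $m'$ adaptive edge updates in all. For some $L=\polylog(n)$, one can maintain in total time $\tO(m+m')$ a partition of each graph's edges into \emph{pieces}, as follows. Each piece has conductance at least $1/L$ and diameter at most $L$. Each vertex is in at most $L$ pieces overall. Once created, a piece only loses edges. After initialization, edges are removed from pieces or placed in new pieces $\tO(m')$ times.
\end{lemma}

We take $L\ge10\ln n$. Let $L_1\ge L$ be a large constant times $L\log n$, and let $K\ge200L_1$ be the next power of two.

\subsection{From Pricing to Block Minima}

A \emph{block} has at most $\rho$ rows and $\rho$ columns. Its \emph{keys} are $w_{uv}-a_u+a_v$, for fixed polynomially bounded grid values $a_x$. Rows and columns are switched off and on, and we want the least key whose row and column are both on.

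\begin{lemma}\label{lem:block}
With high probability over $Q$, the following holds for every block. Given its pairs in $Q$, its minimum can be maintained through $m$ switches in total time $\tO(\rho^{2-\phi/4}+m\rho)$.
\end{lemma}
\begin{proof}
There are $\exp(O(\rho\log n))$ choices of rows, columns and grid offsets. By a union bound, every block contains $O(\rho^{7/4})$ pairs of $Q$. Likewise, every set $\{w^-_{uv}-a_u+a_v<\tau\}$ within a block that has at least $\rho^{5/4}\log^2n$ elements meets $Q$.

We first find a maximal matching among the pairs with key below a grid value $\tau$. Match greedily within $Q$. Among the remaining rows and columns, the set above misses $Q$, so it has $\tO(\rho^{5/4})$ elements. Cut the remainder into $\rho^{3/2}$ sub-blocks of side $\rho^{1/4}$, and price each with threshold $\tau$. A sub-block that returns nothing has no key below $\tau$. The other $\tO(\rho^{5/4})$ sub-blocks are scanned in full, and we finish greedily. This takes time $\tO(\rho^{2-\phi/4})$.

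Let $\gamma$ be the least power of two exceeding the number of switches so far. By binary search, find consecutive grid values $\tau<\tau'$ whose matchings have fewer than $\gamma$ and at least $\gamma$ pairs, respectively. Let $Z$ consist of the endpoints of the first matching and of $\gamma$ pairs of the second. Every pair avoiding $Z$ has key at least $\tau$. The $\gamma$ pairs have key at most $\tau$, and one of them is on. So the minimum is attained at a pair meeting $Z$. If the matching has fewer than $\gamma$ pairs even when $\tau$ exceeds all keys, its endpoints cover every pair and serve as $Z$.

Keep the $O(\gamma\rho)$ pairs that meet $Z$ in a heap. A switch then costs $\tO(\rho)$. Rebuild whenever $\gamma$ doubles.
\end{proof}

\subsection{Tying Vertices to Their Neighbors}

Sampling $\tO(n/b)$ pairs estimates $N_{x,j}$ to within $(b+N_{x,j})/100$. To \emph{refresh} $x$, let $j(x)$ be the least $j$ whose estimate is at least $2b$, and put $\theta_x=\theta_{j(x)}$. Such a $j$ exists, because $N_{x,j}\ge n/3$ at the largest scale. If $j(x)=0$, then $x$ gets no ties. Otherwise, each $e\ni x$ independently becomes a \emph{tie} of $x$ with probability $(k/b)\exp(-s_e/\theta_x)$. A refresh takes time $\tO(n/\rho)$, since $k/b=1/\rho$.

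Splitting the sum at slack $2\theta_j\ln n$ shows that $N_{x,j+1}\le\exp(2)N_{x,j}+1$. Hence $1.9b\le N_{x,j(x)}\le16b$ when $j(x)>0$. With high probability, $x$ then gets between $k$ and $20k$ ties, all of slack at most $L\theta_x$.

A tie \emph{dies} once its slack has moved by more than $\theta_x/K$ since it was drawn. In each iteration we check all ties and estimate $N_{x,j(x)}$ afresh. We refresh $x$, discarding its old ties, if it has fewer than $k/2$ live ties or the estimate exceeds $50b$. After this, every $x$ with $j(x)>0$ has at least $k/2$ live ties and $N_{x,j(x)}\le51b$.

\begin{lemma}\label{lem:ties}
With high probability:
\begin{enumerate}[(i)]
\item After the first iteration of an epoch, there are $\tO(D)$ refreshes and $\tO(kD)$ deaths in that epoch.
\item Let $\pi$ be an iterate and let $\pi'=\pi_\lambda$ be as in Proposition \ref{prop:ds}(b). At most $B_0=O(K^2k\beta)$ live ties $e$, over all owners $x$, have $|s_e(\pi')-s_e(\pi)|>\theta_x/K$.
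\end{enumerate}
\end{lemma}
\begin{proof}
The iterates depend on the ties, so we use a union bound. Fix in advance an independent uniform variable for each triple of iteration, vertex and pair, and use it to decide whether that tie is drawn. A \emph{history} lists the iterates, the times and scales of the refreshes and, for (ii), an iteration and a point $\pi'$. There are $\exp(\tO(nR))$ histories. For a fixed history, the number of deaths and the count in (ii) are sums of independent indicators. So, in all histories at once, each is at most twice its mean plus $\tO(nR)=o(k\beta)$. It remains to bound the means for the history that occurs.

For $x$ with $j(x)>0$, write $A^i=A_{x,j(x)}(\pi^i)$ and $m_{x,i}=\min\{1,\|A^{i+1}-A^i\|\}$, using the scale in force after iteration $i$. Lemma \ref{lem:move} gives $\sum_xm_{x,i}^2=O(\beta)$. A \emph{life} $\ell$ of $x$ is the period from a refresh to the next refresh or to the end of the epoch. Let $m(\ell)$ be the sum of $m_{x,i}$ over that period. By Cauchy--Schwarz, $\sum_\ell m(\ell)^2=O((\delta R)^2\beta)=O(D)$ over the lives of an epoch.

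In a life starting at iteration $r$, the pair $e$ is drawn with probability $k(A^r_e)^2$. If it dies, then $\sum_i|A^{i+1}_e-A^i_e|\ge A^r_e/(4K)$. By Minkowski's inequality, the mean number of deaths is at most $16K^2k\big(\sum_i\|A^{i+1}-A^i\|\big)^2$. It is also at most $16k$, so it is $O(K^2k\,m(\ell)^2)$. This bounds the deaths.

A life with $j(x)>0$ ends early only if $k/2$ ties die or $\|A\|$ rises from at most $4$ to at least $7$. The latter forces $m(\ell)\ge1$. By Lemma \ref{lem:sample}, only $O(\beta)$ vertices per iteration have $j(x)=0$, and $\delta R\beta\le D$. This proves (i).

For (ii), let $A=A_{x,j(x)}(\pi)$ and $A'=A_{x,j(x)}(\pi')$. A live tie has $A_e^r\le2A_e$, and if it is counted then $|A'_e-A_e|\ge A_e/(4K)$. The mean is therefore $O(K^2k)\sum_x\min\{1,\|A-A'\|^2\}$, which is $O(K^2k\beta)$ by Lemma \ref{lem:move}.
\end{proof}

\subsection{From Ties to Rigid Classes}

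For each side and each scale, form the graph of live ties whose owners have that side and scale. Apply Lemma \ref{lem:exp} to these graphs. By Lemma \ref{lem:ties}, they undergo $\tO(kD)$ updates per epoch. Put
\[
\mu=k/(8L),\qquad f=\lfloor4LB_0/\mu\rfloor+1=\tO(\beta).
\]
When a piece is created, its \emph{members} are the owners with at least $2\mu$ neighbors of degree at least $2f$ in the piece. We split them into as few \emph{classes} of size at most $k$ as possible. A member is \emph{deleted} from its class once it has fewer than $\mu$ neighbors of degree at least $f$ in the piece. Empty classes are discarded. A vertex may be in up to $L$ classes, and it is \emph{loose} if it is in none. A class $G$ has the scale $\theta_G$ of its piece, which is the current scale of each of its members.

\begin{lemma}\label{lem:classes}
After the first iteration of an epoch, $\tO(D)$ memberships are created or deleted in that epoch. At any time there are $\tO(n/k)$ classes and $\tO(n/\rho^5)$ loose vertices.
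\end{lemma}
\begin{proof}
A new member accounts for $2\mu$ edges of a new piece. A deleted member has lost $\mu$ of its qualifying edges. Each of these was either removed, or leads to a neighbor whose degree fell from at least $2f$ to below $f$. Such a neighbor has lost more edges than it retains. So there are at most $2/\mu$ deletions per removed edge, and the first claim follows from Lemma \ref{lem:exp}.

A piece with a member has at least $\mu$ vertices, so there are $\tO(n/k)$ such pieces. An epoch creates $\tO(n)$ memberships in all. This bounds the number of classes.

Let $x$ be loose with $j(x)>0$. Degrees in a piece only decrease, so in each piece $x$ has fewer than $2\mu$ neighbors of degree at least $2f$. Hence at least $k/2-2\mu L=k/4$ of its ties end at a vertex of degree below $2f$ in the corresponding piece. There are at most $4nLf$ such ties overall. The number of loose vertices is thus $\tO(nf/k+\beta)=\tO(n/\rho^5)$.
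\end{proof}

Let $\pi^G$ be the iterate at which $G$ was created. Two current members of $G$ are joined by at most $L$ live ties of its piece. The slack of each has moved by at most $2\theta_G/K$ since that time. So the difference of their potentials has moved by at most $\theta_G/100$.

For classes $G\subseteq X$ and $G'\subseteq Y$, define the key $\kappa_{uv}=w_{uv}-\pi^G_u+\pi^{G'}_v$, and let $\theta=\max(\theta_G,\theta_{G'})$. For any two pairs $e,e'$ of current members,
\begin{equation}\label{eq:keys}
\big|(s_e-s_{e'})-(\kappa_e-\kappa_{e'})\big|\le\theta/50.
\end{equation}
The same holds for a loose vertex and an opposite class, if we treat the vertex as a singleton with scale $0$ and reference potential $0$.

\subsection{The Constraint Set}

For each pair of opposite classes we keep a matching $M$ on the current members, with two properties. First, no pair of unmatched members has a smaller key than any pair of $M$. Second, $M$ has $f$ pairs, or has fewer and leaves no pair of unmatched members. The set $H$ consists of:
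\begin{enumerate}
\item a fixed perfect matching, the live ties, and all pairs of loose vertices;
\item each matching $M$ and, for each vertex it matches, the $f$ pairs of least key from that vertex to the opposite class (all such pairs, if there are fewer);
\item for each loose vertex and each opposite class, the $f$ pairs of least key between them;
\item for each pair of classes, and each loose vertex with each opposite class, the \emph{near} pairs. These are the pairs with $\kappa_e\le\kappa_{e_0}-s_{e_0}+0.6\,\theta$, where $e_0$ is any one current pair.
\end{enumerate}
By \eqref{eq:keys}, every pair of slack at most $\theta/2$ is near, which gives Proposition \ref{prop:ds}(a). Also by \eqref{eq:keys}, a near pair has slack at most $\theta=\theta_x$ for an endpoint $x$ that is a member. Since $N_{x,j(x)}=O(b)$, there are $\tO(nb)$ near pairs, counted with multiplicity. Lemma \ref{lem:classes} and $f/k=\tO(\rho^{-5})$ now give $|H|=\tO(n^2/\rho^{10})=\tO(n^2/(\rho R))$.

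\begin{lemma}
Proposition \ref{prop:ds}(b) holds.
\end{lemma}
\begin{proof}
Let $\Delta=K\lambda(z-\pi)$. Then $\pi+\Delta\in P_H$, so $\Delta_u-\Delta_v\le s_{uv}$ on $H$, where slacks are taken at $\pi$. Call a live tie \emph{broken} if $|\Delta_u-\Delta_v|$ exceeds its scale. By Lemma \ref{lem:ties}(ii), at most $B_0$ ties are broken.

\emph{Few vertices deviate.} Consider a piece $\Gamma$ of scale $\theta$ with $B_\Gamma$ broken ties. Let $\Delta_\Gamma$ be a degree-weighted median of $\Delta$ on $\Gamma$, and let $V_r=\{x\in\Gamma:\Delta_x>\Delta_\Gamma+r\theta\}$. An unbroken edge leaving $V_{r+1}$ ends in $V_r$. By the conductance bound,
\[
\vol(V_r)\ge(1+1/L)\vol(V_{r+1})-B_\Gamma\qquad(r\ge0).
\]
If $\vol(V_{L_1})>2LB_\Gamma$, the volumes would grow by a factor $1+1/(2L)$ at each of $L_1$ levels, which is impossible. The same argument applies below the median. Call $x$ \emph{deviant} in $\Gamma$ if $|\Delta_x-\Delta_\Gamma|>L_1\theta$. Over all pieces, the deviants have volume at most $4LB_0<\mu f$.

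This has two consequences. Members have degree at least $\mu$, so there are fewer than $f$ deviant members in all. Also, every member has a non-deviant neighbor, since it has $\mu$ neighbors of degree at least $f$. The tie to that neighbor lies in $H$ and has slack at most $2L\theta$. So every member, deviant or not, satisfies
\begin{equation}\label{eq:safe}
\Delta_u\le\Delta_\Gamma+3L_1\theta\quad\text{if it is }u\in X,\qquad\qquad \Delta_v\ge\Delta_\Gamma-3L_1\theta\quad\text{if it is }v\in Y.
\end{equation}

\emph{Pairs outside $H$.} Let $(u,v)\notin H$. Choose a class for each endpoint that is not loose, and let $\theta$ be the larger scale. Then $s_{uv}>\theta/2$.

Suppose $u$ is loose or matched. One of its $f$ listed pairs $(u,v')$ has $v'$ non-deviant, and $\kappa_{uv'}\le\kappa_{uv}$. By \eqref{eq:keys} and \eqref{eq:safe},
\[
\Delta_u-\Delta_v\le s_{uv'}+(\Delta_{v'}-\Delta_v)\le s_{uv}+5L_1\theta.
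\]
The case where $v$ is loose or matched is symmetric.

Otherwise both are unmatched members, so $M$ has $f$ pairs. One of them, $(u',v')$, has no deviant endpoint, and $\kappa_{u'v'}\le\kappa_{uv}$. Then
\[
\Delta_u-\Delta_v\le s_{u'v'}+8L_1\theta\le s_{uv}+9L_1\theta.
\]
In every case $\Delta_u-\Delta_v\le19L_1s_{uv}$. Thus $\pi_{2\lambda}=\pi+2\Delta/K$ has nonnegative slack outside $H$. It lies in $P_H$ by convexity, and therefore in $P$.
\end{proof}

\subsection{Running Time}

\paragraph{Maintaining the matchings.} Tile each pair of classes with blocks, and keep a heap of the block minima. Matched and deleted members are switched off. A switch touches $O(k/\rho)$ blocks, so it takes amortized time $\tO(k)$.

We build $M$ by taking the least available pair, up to $f$ times. When a matched member is deleted, we remove its pair, switch its partner on, and add the least available pair if there is one. This preserves both properties of $M$. For the first, suppose the partner remains unmatched. Then the added pair was available before, so its key is at least every old key of $M$. All pairs still available have keys at least that large. For the second, if no pair was available before, then every newly available pair contains the partner.

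Each matched vertex keeps its pairs to the opposite class in a search tree ordered by key. Each loose vertex does so for every opposite class. A deletion then costs $\tO(k)$ per opposite class and $\tO(1)$ per loose vertex, which is $\tO(n)$ in all.

\paragraph{Start of an epoch.} Refreshing all vertices takes time $\tO(n^2/\rho)$. There are $\tO((n/\rho)^2)$ blocks. Distributing $Q$ among them takes time $\tO(n^2\rho^{-1/4})$. The first term of Lemma \ref{lem:block}, summed over all blocks, is $\tO(n^2\rho^{-\phi/4})=\tO(\delta^2n^2)$. The initial matchings and search trees take time $\tO(n^2/\rho^5)$.

\paragraph{Changes within an epoch.} For a class created later in the epoch we make no pricing calls, and store each of its blocks as an explicit heap. Building its blocks, matchings and trees costs $\tO(n)$ per member. A refresh, a deletion or a newly loose vertex also costs $\tO(n)$. By Lemmas \ref{lem:ties} and \ref{lem:classes}, the total is $\tO(nD)=\tO(\delta^2n^2)$.

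\paragraph{Each iteration.} Checking ties, estimates and memberships takes time $\tO(nk+n^2/b)$. Near pairs at matched or loose vertices are read from the search trees. The other near pairs are found by scanning each block whose minimum is near. Every scanned block contains a near pair, so this takes time $\tO(nb\rho^2)$. One iteration thus costs $\tO(n^2/\rho^{10})$.

\medskip
There are $\tO(1/\delta)$ epochs and $\tO(\rho^9)$ iterations, so the total time is $\tO(\delta n^2)$. This completes the proof of Proposition \ref{prop:ds}.\qed

\appendix
\section{Trees and Expanders}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:tree}]
CP gives $2c$-approximate batch nearest neighbor search in time $\tO(n^{2-\phi/2})$, as follows. Split the queries and the targets into groups of $\sqrt n$. For $r=1,2,4,\dots$ and each pair of groups, call CP on the unanswered queries. If the returned distance is at most $cr$, record the answer and repeat the call. This makes $\tO(n)$ calls.

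Andoni, Paez, Singal and Zhang \cite{APSZ26} show that, if $c$-approximate batch search takes time $\tau(n)$, then an $O(ck)$-spanner with $\tO(kn^{1+1/2k})$ edges can be built in time $\tO(kn^{1/k}\tau(n))$. Take $k=\log n$. Then sample the tree of \cite{FRT04} for the spanner's metric. It dominates that metric and has expected stretch $O(\log n)$. It can be sampled in time near-linear in the number of edges \cite{MS09}.
\end{proof}

In $\ell_1$, the quadtree of \cite{AIK08} can be used instead, with $\eta$ smaller by a polylogarithmic factor.

\begin{proof}[Proof of Lemma \ref{lem:exp}]
We recall the argument of \cite{BBG22}. It uses two results of \cite{SW19}, for some $\psi=1/\polylog(n)$. First, at least half the edges of a graph can be covered by vertex-disjoint subgraphs of conductance at least $\psi$, in near-linear time and with high probability. Second, let such a subgraph with $m$ edges undergo $i\le\psi m/10$ online deletions. One can deterministically prune a growing vertex set of volume at most $8i/\psi$, in total time $\tO(i)$, so that the rest has conductance at least $\psi/6$.

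Applying the first result $O(\log n)$ times partitions any edge set into pieces. Keep the initial edges in one layer. Keep inserted edges in $O(\log n)$ further layers, which are merged and decomposed again as in a binary counter. Handle deletions by pruning, and reinsert the pruned edges. A piece that exceeds its deletion limit is pruned entirely. Then $m'$ updates cause $\tO(m')$ insertions, and the counter moves $\tO(m')$ edges. Conductance $\psi/6$ implies diameter $O(\log n/\psi)$.
\end{proof}

\end{document}
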